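# OPTIMAL INFERENCE IN SPARSE HIGH-DIMENSIONAL REGRESSION MODELS WITH ARBITRARY COVARIATES

Claude

*Autonomous unpublished manuscript*

We ask how accurately a linear combination of regression coefficients can be estimated when at most $k$ coefficients are nonzero and nothing is assumed about their size. We show that, in smooth parametric models, $k$-sparse parameters can imitate every dense perturbation with $\ell_1$ norm of order $k/\sqrt{n\log k}$, up to an independent random shift. In linear regression this gives a lower bound, in the form of a convex program, for every covariate matrix and every linear functional. Under a sparse eigenvalue condition, a debiased estimator attains the bound up to a logarithmic factor for all $k$. It attains the exact constant whenever the value of the program is insensitive to logarithmic changes in $k$, which identifies the efficiency bound of the sparse model. For well-conditioned covariates with $p<n$, ordinary least squares is efficient as soon as $k\gg\sqrt{p\log p}$. When $p\gg n$, no covariate matrix permits uniform root-$n$ inference on most coefficients unless $k=O(\sqrt n)$. We also characterize the minimax risk under sub-Gaussian errors with no eigenvalue condition.

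**1. Introduction.** Suppose that we observe

$$
(1)\qquad y=X\beta+\varepsilon ,
$$

where $X$ is a fixed $n\times p$ matrix whose columns satisfy $\|x_j\|^2\le n$ and the errors have standard deviation $\sigma$. The vector $\beta$ belongs to the set $\Theta_k$ of vectors with at most $k$ nonzero entries. The target is $a^\top\beta$ for a given $a\ne0$, such as a single coefficient. We seek the best accuracy that can be guaranteed over $\Theta_k$ for the matrix $X$ at hand. The answer will be expressed through

$$
(2)\qquad \omega(R)=\max\{a^\top\delta:\|X\delta\|\le\sigma,\ \|\delta\|_1\le R\}
=\min_w\{\sigma\|w\|+R\|a-X^\top w\|_\infty\}.
$$

The two expressions agree by convex duality. Neither involves a sparsity constraint.

Huang, Horowitz and Ma (2008) proved that bridge estimators behave asymptotically like least squares in the true submodel, and derived standard errors from this oracle property. For $p>n$ they obtained the same conclusion by a two-step method, assuming partial orthogonality and $k=o(\sqrt n)$. Their conditions keep the relevant effects bounded away from zero. Without such a restriction, the oracle approximation is not uniform [Leeb and Pötscher (2008)]. This raises two questions. How much of the oracle's gain can be had uniformly? And can some structure of the covariates support uniform inference beyond $k\approx\sqrt n$?

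Debiased estimators give uniformly valid root-$n$ intervals for suitable designs when $k\log p=o(\sqrt n)$ [Zhang and Zhang (2014), van de Geer et al. (2014), Javanmard and Montanari (2014)]. The known lower bounds concern particular settings. Cai and Guo (2017) obtained the rate $n^{-1/2}+k\log p/n$ for random Gaussian covariates, in the worst case over an unknown covariance matrix. Xie and Huang (2026) study general vectors $a$ in that model. The second term disappears when the covariance matrix is known [Cai and Guo (2017), Javanmard and Montanari (2018)]. Chen et al. (2026) found a $k^2$ sample size barrier for coordinatewise estimation when the signal and noise may depend on the design. Collier, Comminges and Tsybakov (2017) treated the sum of the coefficients in an orthogonal design. For efficiency, the bound of Janková and van de Geer (2018) uses a sparse least favorable direction. Van de Geer (2019) showed that the classical variance can be beaten when that direction is dense, and proved efficiency in some special cases.

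For convex parameter sets, Donoho (1994) gave a theory that applies to every design. Armstrong, Kolesár and Kwon (2020) developed it for regression with a bound on a norm of the coefficients. The resulting lower bounds apply to approximately sparse classes that contain an $\ell_1$ ball, but $\Theta_k$ contains no such ball. General results for unions of convex sets [Cai and Low (2004)] leave a gap of order $\sqrt{k\log p}$ here.

We show that $\Theta_k$ does contain an $\ell_1$ ball in a statistical sense. For well-conditioned designs, the radius of this ball is within a logarithmic factor of the $\ell_1$ error of standard sparse estimators. Thus, for inference on linear functionals, exact sparsity is worth essentially no more than the $\ell_1$ error bound that it implies. The proof combines Maurey's random sparsification [Pisier (1981)] with moment matching [Lepski, Nemirovski and Spokoiny (1999), Cai and Low (2011)]. The new step is to match moments in the jump measure of a compound Poisson prior. Interpolation then reduces the comparison to one coordinate at a time, regardless of the correlations among the covariates.

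Section 2 gives this reduction and the efficiency bounds. Section 3 treats matrices that need not satisfy an eigenvalue condition. Section 4 works out three examples, and Section 5 discusses the remaining gaps. All theorems are proved in Section 6.

**2. Efficiency bounds in sparse models.** Throughout, $k\ge3$ and $p\ge3$, and $c,C$ are positive absolute constants. We write $g$ for a standard normal vector and $\Phi$ for the standard normal distribution function. In limit statements, all quantities may depend on $n$.

We begin with a general family $\{P_\beta:\beta\in\mathbb R^p\}$. For a random vector $W$, let $P_W$ be the law of the data when the parameter is drawn as $W$. The following conditions will be used.

(A1) There is an $h>0$ such that, for every function $\phi$ of the data with $|\phi|\le1$, the function $F(\beta)=\mathrm E_\beta\phi$ is smooth and

$$
|\partial^mF(\beta)/\partial\beta_j^m|\le\sqrt{m!}\,h^{-m}
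\qquad\text{for all }\beta,\ j\text{ and }1\le m\le4\log k .
$$

(A2) Model (1) holds with independent $N(0,\sigma^2)$ errors. In this case we put $h=\sigma/\sqrt n$.

(A3) Every principal submatrix of $X^\top X/n$ of order at most $2k$ has smallest eigenvalue at least $\tau>0$.

Define the two radii

$$
R_-=\frac{kh}{\sqrt{\log k}},\qquad R_+=12kh\sqrt{\frac{\log p}{\tau}} .
$$

(A4) $k\to\infty$, and there are positive $R_1,R_2$ with $R_1/R_-\to0$, $R_+/R_2\to0$ and $\omega(R_2)/\omega(R_1)\to1$.

Condition (A1) concerns one coordinate at a time and allows arbitrary collinearity. It follows from (A2). It also holds, with $h=1/(2\sqrt n)$, for logistic regression with $|x_{ij}|\le1$ and $4\log k\le n$; see Lemma 1. Condition (A3) is needed only for upper bounds.

Condition (A4) is needed only for exact constants, and it typically holds in the root-$n$ regime. To see this, fix $\tau$ and take $R_1=kh/\log p$ and $R_2=kh\log p$. Suppose that $\omega$ varies by a bounded factor on $[h,Kh\log p]$. Since $\omega$ is monotone, the numbers $\log\{\omega(R_2)/\omega(R_1)\}$ for $k=2^i\in[\log p,K]$ sum to $O(\log\log p)$. If $\log\log p=o(\log K)$, all but a vanishing fraction of them tend to zero.

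THEOREM 1 (Sparse imitation of dense parameters). *Assume* (A1). *Let $q\in[0,\infty)^p$ satisfy $\|q\|_1\le R_-/32$. There is a random vector $V$ with the following property. For every $\delta$ with $|\delta_j|\le q_j$ for all $j$, there is a random vector $B_\delta\in\Theta_k$ such that*

$$
\mathrm{TV}\big(P_{\beta_0+\delta+V},\,P_{\beta_0+B_\delta}\big)\le 1/k
\qquad\text{for all }\beta_0\in\mathbb R^p .
$$

*Moreover, $B_\delta$ vanishes wherever $q$ does, and $\|B_\delta\|_1\le kh\sqrt{\log k}$.*

The law of $V$ does not depend on $\delta$, and revealing $V$ can only help the statistician. A procedure for the sparse model must therefore cope with the perturbation $\delta$, even if all $p$ of its entries are nonzero.

Under (A2), define the minimax risk

$$
r_k=\inf_T\sup_{\beta\in\Theta_k}\mathrm E_\beta|T-a^\top\beta|,
$$

and let $\mathcal U_k=\{b\in\Theta_k:\|b\|_1\le kh\sqrt{\log k}\}$.

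THEOREM 2 (Lower bound for every design). *Assume* (A2). *Let $0<\eta\le1$ and $0<R\le\eta^4R_-/46$. For every $\beta_0$, every estimator $T$ and every $t>0$,*

$$
(3)\qquad \sup_{\beta\in\beta_0+\mathcal U_k}
P_\beta\{|T-a^\top\beta|>t\,\omega(R)\}\ \ge\ 2\Phi(-t)-4\eta-\frac1k .
$$

*In particular, $r_k\ge c\,\omega(R_-)$.*

Taking $T$ to be the midpoint of a confidence interval turns (3) into a lower bound on its length. The bound is local. It applies near every $\beta_0$, including points at which an estimator has the oracle property.

COROLLARY 1. *Assume* (A2). *Let the smallest eigenvalue $\rho$ of $X^\top X/n$ satisfy $\rho k^2/(p\log k)\to\infty$, and put $s_n^2=\sigma^2a^\top(X^\top X)^{-1}a$. Then, for every $\beta_0$, $T$ and $t>0$,*

$$
\liminf_{n\to\infty}\ \sup_{\beta\in\beta_0+\mathcal U_k}
P_\beta\{|T-a^\top\beta|>ts_n\}\ge2\Phi(-t).
$$

Least squares on all $p$ covariates attains this bound. For a well-conditioned design, variable selection therefore gives no uniform gain for any linear functional once $k\gg\sqrt{p\log p}$, although $k/p$ may tend to zero.

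For the converse, let $\widetilde\beta$ minimize $\|y-X\beta\|$ over $\Theta_k$. Let $w$ attain the minimum in (2), and set

$$
(4)\qquad T_R=a^\top\widetilde\beta+w^\top(y-X\widetilde\beta).
$$

This is the usual debiased estimator, with weights of the kind used by Javanmard and Montanari (2014) and Armstrong, Kolesár and Kwon (2020). Our contribution is its optimality for each individual design.

THEOREM 3 (Minimax rate and efficiency). *Assume* (A2) *and* (A3).

(i) *We have*

$$
c\,\omega(R_-)\le r_k\le\sup_{\beta\in\Theta_k}\mathrm E_\beta|T_{R_+}-a^\top\beta|
\le\omega(R_+)\le12\sqrt{\frac{\log k\,\log p}{\tau}}\ \omega(R_-).
$$

(ii) *Assume also* (A4), *and put $s_n=\omega(R_-)$. Then*

$$
(T_{R_2}-a^\top\beta)/s_n\to_D N(0,1)
$$

*uniformly over $\Theta_k$. For every estimator $T$ and every $t>0$,*

$$
\liminf_{n\to\infty}\ \sup_{\beta\in\Theta_k}
P_\beta\{|T-a^\top\beta|>ts_n\}\ge2\Phi(-t).
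$$

Part (i) has no restriction such as $k\le\sqrt n$. Part (ii) shows that $s_n^2$ is the efficient variance, whether or not the least favorable direction is sparse. Under a restricted eigenvalue condition, the LASSO has $\ell_1$ error $O_p(kh\sqrt{\log p})$ [Bickel, Ritov and Tsybakov (2009)]. Using it in (4) gives the same rate in probability and the same limit distribution in polynomial time.

The next result covers the random covariates considered by van de Geer (2019).

THEOREM 4 (Random covariates). *Let the rows of $X$ be independent $N(0,\Sigma)$ vectors, independent of the normal errors, where $\Sigma$ is known and $\Sigma_{jj}\le1$. Replace $X$ by $(n\Sigma)^{1/2}$ in* (2), (A3) *and* (A4). *If these conditions hold and $k\log p/n\to0$, then Theorem* 3(ii) *holds unconditionally, with a sample-splitting version of* (4).

**3. Bounds without eigenvalue conditions.** The inequalities above can be evaluated for any given matrix. We now show that, when $p\gg n$, no choice of matrix avoids the restriction $k=O(\sqrt n)$.

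THEOREM 5 (Universal square-root barrier). *Let $0<\eta<1$, $p\ge4n/\eta$ and $k\ge\max(8,\sqrt n)$.*

(i) *Under* (A2), *for all but at most $\eta p$ indices $j$, every estimator $T$ satisfies*

$$
\sup_{\beta\in\Theta_{k+1}}P_\beta\left\{|T-\beta_j|\ge
\frac{\sqrt\eta\,\sigma k}{51\,n\sqrt{3+\log(k/\sqrt n)}}\right\}\ge\frac13 .
$$

(ii) *In logistic regression with $|x_{ij}|\le1$ and $4\log k\le n$, the same conclusion holds with threshold $\sqrt\eta\,k/(182\,n\sqrt{\log k})$.*

In the linear model, the threshold is of larger order than $\sigma/\sqrt n$ whenever $k/\sqrt n\to\infty$, however slowly. This remains so if $\sigma$ is known and the statistician chooses $X$.

When (A3) fails, $\ell_1$ error need not be the right measure of an initial estimator. To describe the general case, define

$$
\Omega_k=\inf\big\{\sigma\,\mathrm EN(g):\ N\text{ is a seminorm on }\mathbb R^n,\
|a^\top\delta|\le N(X\delta)\text{ for all }\delta\in\Theta_k\big\},
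$$

with $\inf\varnothing=\infty$. We also consider the following class of errors.

(B1) $\mathrm E\exp(u^\top\varepsilon)\le\exp(\sigma^2\|u\|^2/2)$ for all $u\in\mathbb R^n$.

Condition (B1) permits dependence and unequal variances. Let $r_k^*$ be defined like $r_k$, with the supremum also taken over error laws satisfying (B1).

THEOREM 6 (Arbitrary covariate matrices). *For every $X$, $a$ and $k\le p$:*

(i) $\ \Omega_k/2\le r_k^*\le C\,\Omega_{2k}$.

(ii) *For independent normal errors, $r_k\le2\Omega_{2k}$, and $r_K\ge c\,\Omega_k$ whenever $K\ge4k^{3/2}\log p$.*

The upper bounds come from best subset selection with the residual measured in the seminorm $N$. Thus, under (B1), a minimum distance estimator is optimal for every design, up to a constant and a doubling of $k$.

**4. Examples.** In each example the target is $\beta_1$ and (A2) holds.

EXAMPLE 1. Suppose that $\|x_1\|^2=n$ and $|x_1^\top x_l|\le c_0\sqrt n$ for $l\ne1$. This is the order of correlation in the partial orthogonality condition of Huang, Horowitz and Ma (2008). Taking $\delta=he_1$ and $w=x_1/n$ in (2) gives

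$$
h\le\omega(R)\le h+c_0R/\sqrt n\qquad(R\ge h).
$$

If $\tau$ is bounded below, $k\to\infty$ and $k\sqrt{\log p}=o(\sqrt n)$, the efficient variance is $\sigma^2/n$. Unions of mutually unbiased orthogonal bases have these properties for every column, with $p/n\to\infty$ [Calderbank et al. (1997)]. Hence the critical sparsity in Theorem 5(i) is optimal up to a factor $\sqrt{\log p}$.

EXAMPLE 2. Let all columns have squared norm $n$, and let $x_2,\ldots,x_p$ be orthogonal. Write $x_1=\sum_{l\ge2}\gamma_lx_l+v$, with $v$ orthogonal to these columns. Suppose that $\gamma$ is supported on finitely many disjoint groups. The $i$th group has size of order $p^{\theta_i}$, and on it $\gamma$ is constant with squared norm $\rho_i$. The $\rho_i$ are fixed and have sum less than one. Let $k\asymp p^\theta$, where $0<\theta<1$ and $2\theta\ne\theta_i$ for all $i$. Then

$$
s_n^2\sim\frac{\sigma^2}{n\big(1-\sum_{i:\theta_i<2\theta}\rho_i\big)} .
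$$

Indeed, let $I$ be the union of the groups with $\theta_i<2\theta$, and put $\bar x=x_1-\sum_{l\in I}\gamma_lx_l$. The choices $\delta=\sigma(e_1-\gamma_I)/\|\bar x\|$ and $w=\bar x/\|\bar x\|^2$ show that $\omega(R)\sim\sigma/\|\bar x\|$ for $kh/\log p\le R\le kh\log p$. An efficient estimator pays in full for every group with far fewer than $k^2$ members, although only $k$ coefficients can be nonzero. It pays nothing for the larger groups.

EXAMPLE 3. Draw the columns independently and uniformly from the sphere of radius $\sqrt n$, and then hold them fixed. Suppose that $n^3\le p\le\exp(n^{1/5})$, $k\ge8$ and $k\log p=o(n)$. We show in Section 6 that, with probability tending to one,

$$
(5)\qquad r_k\asymp\sigma\left(\frac1{\sqrt n}+\frac{k\log p}{n}\right).
$$

Thus the upper bound $\omega(R_+)$ can be of the exact order. Knowledge of the covariate distribution does not remove the second term if validity is required conditionally on $X$.

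**5. Concluding remarks.** For a design satisfying a sparse eigenvalue condition, the convex program (2) determines the attainable accuracy for every linear functional and every sparsity level, up to a logarithmic factor. Under (A4) it gives the exact efficient variance. This variance may equal that of the oracle, that of the full regression, or a value strictly between them. For $p\gg n$, the square-root restriction on $k$ is a property of all fixed designs.

Two gaps remain. First, the general rate is determined only up to $\sqrt{\log k\log p}$, which is substantial when $p$ is exponentially large. Second, the lower bound in Theorem 6(i) uses dependent errors. For independent normal errors and completely unrestricted designs, our bounds compare sparsity $k$ with sparsity of order $k^{3/2}\log p$. We do not know the best exponent in that comparison.

**6. Proofs.** The function $\omega$ is nondecreasing and concave, with $\omega(0)=0$. Hence $\omega(R)/R$ is nonincreasing. We use this fact without further comment.

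LEMMA 1. *Condition* (A1) *holds under* (A2). *It also holds, with $h=1/(2\sqrt n)$, in the logistic model of Theorem* 5(ii).

PROOF. Under (A2), differentiation of the normal density gives

$$
\partial_j^mF(\beta)=(\|x_j\|/\sigma)^m\,\mathrm E\{\phi(X\beta+\varepsilon)\mathrm{He}_m(\xi)\},
$$

where $\xi$ is standard normal and $\mathrm{He}_m$ is the $m$th Hermite polynomial. The claim follows from $\mathrm E\,\mathrm{He}_m(\xi)^2=m!$.

In the logistic model, $z\mapsto F(\beta+ze_j)$ is analytic on the complex disc $|z|\le1$. For real $u$ and $|v|\le1$,

$$
|1+e^{u+iv}|^2\ge(1+e^u)^2(1-v^2/4)\ge(1+e^u)^2e^{-v^2/2}.
$$

Summing the absolute values of the complex likelihoods over $\{0,1\}^n$ gives $|F(\beta+ze_j)|\le e^{n|z|^2/4}$. For $m\le n$, Cauchy's estimate at radius $\sqrt{m/n}$ yields

$$
|\partial_j^mF|\le m!\,(n/m)^{m/2}e^{m/4}\le\sqrt{m!}\,(2\sqrt n)^m.\qquad\square
$$

We next construct the priors. Fix an integer $M\ge1$. Bernstein's inequality states that $|f'(0)|\le M\max_{[-1,1]}|f|$ for polynomials of degree at most $M$. By separation in this finite-dimensional space, the functional $f\mapsto f'(0)/M$ is a finite convex combination of signed point evaluations. Hence there is a finitely supported signed measure $\mu$ on $[-1,1]$ such that

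$$
(6)\qquad |\mu|([-1,1])\le M,\qquad \int f\,d\mu=f'(0)\quad\text{if }\deg f\le M .
$$

In particular, $\mu$ has total mass zero. For $A>0$, let $\mu_j$ be its image under $u\mapsto Aue_j$. Given $\delta$, put

$$
\nu=A^{-1}\sum_j\delta_j\mu_j,\qquad
\Delta(\delta)=\sup_{|\phi|\le1}\ \sup_\beta
\left|\int F(\beta+v)\,\nu(dv)-\delta^\top\nabla F(\beta)\right| .
$$

LEMMA 2. *Assume* (A1), *and let $q\ge0$ satisfy $M\|q\|_1/A\le k/4$. There are random vectors $V$ and $B_\delta$, for $|\delta_j|\le q_j$, such that for all $\beta_0$,*

$$
\mathrm{TV}(P_{\beta_0+\delta+V},P_{\beta_0+B_\delta})\le e^{-k/2}+\Delta(\delta)/2 .
$$

*Here $B_\delta\in\Theta_k$ vanishes wherever $q$ does, and $\|B_\delta\|_1\le kA$.*

PROOF. Put $\Lambda=A^{-1}\sum_jq_j|\mu_j|$. For $0\le s\le1$, the measure $\Lambda+s\nu$ is nonnegative. Its total mass $\lambda\le k/4$ does not depend on $s$. Consider the compound Poisson law

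$$
Q_s=e^{-\lambda}\sum_{l\ge0}\frac{(\Lambda+s\nu)^{*l}}{l!}.
$$

Termwise differentiation in total variation norm gives $dQ_s/ds=\nu*Q_s$. The function $F$ and its gradient are bounded. Therefore, with $W_s=\beta_0+(1-s)\delta+Z_s$ and $Z_s\sim Q_s$,

$$
\frac d{ds}\mathrm EF(W_s)=\mathrm E\left\{\int F(W_s+v)\,\nu(dv)-\delta^\top\nabla F(W_s)\right\}.
$$

Integration over $s$ shows that $\mathrm{TV}(P_{W_0},P_{W_1})\le\Delta(\delta)/2$.

Let $V=Z_0$, whose law does not involve $\delta$. The vector $Z_1$ is a sum of a Poisson$(\lambda)$ number of jumps. Each jump affects at most one coordinate in the support of $q$ and has size at most $A$. Let $B_\delta=Z_1$ if there are at most $k$ jumps, and let $B_\delta=0$ otherwise. The latter event has probability at most $\exp\{-k+(e-1)k/4\}\le e^{-k/2}$. $\square$

PROOF OF THEOREM 1. Take $M=\lceil2\log k\rceil\le3\log k$ and $A=e^{-3/2}h\sqrt M$. Then $A\le h\sqrt{\log k}$ and

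$$
M\|q\|_1/A\le e^{3/2}\sqrt3\,k/32\le k/4 .
$$

Expand $u\mapsto F(\beta+Aue_j)$ to degree $M$ at zero. By (A1) and the inequality $m!\ge(m/e)^m$, the remainder on $[-1,1]$ is at most

$$
\frac{(A/h)^{M+1}}{\sqrt{(M+1)!}}\le e^{-(M+1)} .
$$

By (6), the Taylor polynomial integrates to $A\,\partial_jF(\beta)$. It follows that

$$
\Delta(\delta)\le\frac{M\|\delta\|_1}{A}\,e^{-(M+1)}\le\frac1{4ek}.
$$

Since $e^{-k/2}\le2/(ek)$, Lemma 2 gives the result. $\square$

PROOF OF THEOREM 2. Write $\omega=\omega(R)$, and let $\delta$ attain the maximum in (2). The value of $a^\top\beta$ fluctuates under our priors. To keep track of it, we append to the data an artificial observation

$$
y_0=a^\top\beta+\eta^2\omega\,\xi ,
$$

where $\xi$ is an independent standard normal variable. The estimator $T$ does not use $y_0$.

Suppose first that $R\ge h$. The vectors $\pm he_j$ are feasible in (2), so $|a_j|\le\omega/h$. After each row is divided by its error standard deviation, the augmented columns have squared norms at most $h^{-2}(1+\eta^{-4})$. By the proof of Lemma 1, the augmented model satisfies (A1) with $\eta^2h/\sqrt2$ in place of $h$. Since $32\sqrt2<46$, Theorem 1 applies with $q_j=\eta^{-2}|\delta_j|$. We obtain a single $V$ such that, for every $|\theta|\le\eta^{-2}$, the law of $(y,y_0)$ at $\beta_0+\theta\delta+V$ is within $1/k$ of a mixture over $\beta_0+\mathcal U_k$.

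If $R<h$, the constraint $\|X\delta\|\le\sigma$ is redundant, so $\delta$ can be chosen with one nonzero entry. The same conclusion then holds with $V=0$.

Let $\alpha$ be the left side of (3). We have $P(|y_0-a^\top\beta|>\eta\omega)\le\eta^2$. Under each sparse mixture, the event $\{|T-y_0|>(t+\eta)\omega\}$ therefore has probability at most $\alpha+\eta^2$. Now generate the data at $\beta_0+\theta\delta+V$ and set

$$
\widehat\theta=\{T-a^\top(\beta_0+V)\}/\omega .
$$

Transferring the preceding bound and removing the artificial error gives

$$
(7)\qquad P(|\widehat\theta-\theta|>t+2\eta)\le\alpha+2\eta^2+1/k
\qquad(|\theta|\le\eta^{-2}).
$$

The variable $\widehat\theta$ is a function of $\theta X\delta+\varepsilon$ and the independent vector $V$. Since $\|X\delta\|\le\sigma$, it can be realized as a randomized estimator based on one observation $Z\sim N(\theta,1)$.

Let $\theta$ be uniform on $[-b,b]$, where $b=\eta^{-2}$. Any interval of length $2u$ has standard normal measure at most $1-2\Phi(-u)$. Integrating first in $\theta$, and treating $|Z|\le b$ and $|Z|>b$ separately, we obtain

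$$
P(|\widehat\theta-\theta|\le u)\le1-2\Phi(-u)+\frac1b\int_0^\infty\Phi(-v)\,dv
\le1-2\Phi(-u)+0.4\eta^2 .
$$

Take $u=t+2\eta$. Combining this with (7) and $2\Phi(-t-2\eta)\ge2\Phi(-t)-1.6\eta$ proves (3).

For $t=1/4$ and $\eta=1/20$, the right side of (3) exceeds $1/4$. Hence $r_k\ge c\,\omega(R_-)$. $\square$

PROOF OF COROLLARY 1. If $\|X\delta\|\le\sigma$, then $\|\delta\|_1\le R:=h\sqrt{p/\rho}$. Thus $\omega(R)=s_n$. The hypothesis implies $k\to\infty$ and $R/R_-\to0$. Apply (3) with $\eta=(46R/R_-)^{1/4}$. $\square$

PROOF OF THEOREM 3. Let $\Pi_S$ be the projection onto the span of the columns indexed by $S$. Gaussian concentration and the maximal inequality for sub-Gaussian variables give

$$
(8)\qquad \mathrm E\max_{|S|\le m}\|\Pi_Sg\|\le\sqrt m+\sqrt{2m\log p}.
$$

Put $d=\widetilde\beta-\beta\in\Theta_{2k}$. By the definition of $\widetilde\beta$, we have $\|Xd\|^2\le2\varepsilon^\top Xd$. Hence $\|Xd\|\le2\max_{|S|\le2k}\|\Pi_S\varepsilon\|$, and (A3) and (8) imply

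$$
\mathrm E\|d\|_1\le\sqrt{\frac{2k}{n\tau}}\ 8\sigma\sqrt{k\log p}\le R_+ .
$$

Also,

$$
(9)\qquad T_R-a^\top\beta=w^\top\varepsilon+(a-X^\top w)^\top d .
$$

For $R=R_+$, its expected absolute value is at most $\omega(R_+)$. Theorem 2 and the inequality $\omega(R_+)\le(R_+/R_-)\omega(R_-)$ complete part (i).

For part (ii), use the weights for $R_2$. The last term in (9) has expected absolute value at most $(R_+/R_2)\omega(R_2)=o(s_n)$. By (2),

$$
\omega(R_1)-(R_1/R_2)\omega(R_2)\le\sigma\|w\|\le\omega(R_2).
$$

Thus $\sigma\|w\|/s_n\to1$, which proves uniform asymptotic normality. The lower bound is (3) with $\beta_0=0$, $R=R_1$ and $\eta=(46R_1/R_-)^{1/4}$. $\square$

PROOF OF THEOREM 4. For the lower bound, fix $\eta$ and repeat the proof of Theorem 2 with $R=R_1$. For $m\le n$, we have $(\mathrm E\|x_j\|^m)^{1/m}\le\sqrt{2n}$. Averaging the conditional derivative bounds over $X$ shows that, when $R\ge h$, the augmented model satisfies (A1) with $\eta^2h/3$ in place of $h$. Since $R_1/R_-\to0$, inequality (7) holds for large $n$. Moreover, $\|X\delta\|/\sigma\le1+o_p(1)$. Apply the bound for a normal mean conditionally on $X$, and then let $n\to\infty$ and $\eta\to0$.

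For the upper bound, choose $n_1=o(n)$ such that $k\log p/n_1\to0$ and $R_+\sqrt{n/n_1}=o(R_2)$. Compute $\widetilde\beta$ from the first $n_1$ observations, whose covariate matrix we denote by $X_{(1)}$. The singular value bound for Gaussian matrices and a union bound over supports show that, with probability tending to one, $\|X_{(1)}v\|^2\ge n_1v^\top\Sigma v/2$ for all $v\in\Theta_{2k}$. The preceding proof then gives, uniformly in $\beta$,

$$
\|\Sigma^{1/2}d\|=o_p(\sigma),\qquad \|d\|_1=o_p(R_2).
$$

The minimizer in (2) at $R_2$ has the form $w=\Sigma^{1/2}\gamma/\sqrt n$. With $z_i^\top$ denoting the $i$th row of $X$, define

$$
T=a^\top\widetilde\beta+\frac1{n-n_1}\sum_{i>n_1}(\gamma^\top z_i)(y_i-z_i^\top\widetilde\beta).
$$

Its error is

$$
(a-\Sigma\gamma)^\top d
-\frac1{n-n_1}\sum_{i>n_1}\gamma^\top(z_iz_i^\top-\Sigma)d
+\frac1{n-n_1}\sum_{i>n_1}(\gamma^\top z_i)\varepsilon_i .
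$$

As before, $\sigma^2\gamma^\top\Sigma\gamma/n\sim s_n^2$, and the first term is $o_p(s_n)$. Given $d$, the second term has mean zero and variance at most $2(\gamma^\top\Sigma\gamma)(d^\top\Sigma d)/(n-n_1)=o_p(s_n^2)$. The third is a scaled average of products of independent standard normal variables, so the central limit theorem applies. $\square$

For normal errors, the next lemma refines the bound on $\Delta$. Write $G^{\circ m}$ for the entrywise $m$th power of a matrix $G$.

LEMMA 3. *In the normal linear model with $\sigma=1$ and $G=X^\top X$,*

$$
\Delta(\delta)^2\le\frac{M^2}{A^2}\sum_{m>M}\frac{A^{2m}}{m!}\,\delta^\top G^{\circ m}\delta .
$$

PROOF. The expression inside the absolute value defining $\Delta$ equals $\mathrm E\{\phi(X\beta+g)D\}$, where

$$
D=\int\exp\{g^\top Xv-\|Xv\|^2/2\}\,\nu(dv)-g^\top X\delta .
$$

Since $\int v\,\nu(dv)=\delta$,

$$
\mathrm ED^2=\iint e^{u^\top Gv}\,\nu(du)\nu(dv)-\delta^\top G\delta .
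$$

The term of degree $m$ in the double integral is

$$
\frac{A^{2m-2}}{m!}\left(\int u^m\,\mu(du)\right)^2\delta^\top G^{\circ m}\delta .
$$

By (6), it equals $\delta^\top G\delta$ for $m=1$ and vanishes for all other $m\le M$. The remaining moments are at most $M$ in absolute value. The Cauchy–Schwarz inequality completes the proof. $\square$

PROOF OF THEOREM 5. Let $H$ be the orthogonal projection onto the row space of $X$. Since $\operatorname{tr}H\le n$, all but at most $\eta p/2$ indices satisfy $H_{jj}\le2n/(\eta p)\le1/2$. Put $v_j=He_j-H_{jj}e_j$. Its $j$th entry is zero, and for these indices

$$
Xv_j=(1-H_{jj})x_j,\qquad \|v_j\|_1\le\sqrt{pH_{jj}}\le\sqrt{2n/\eta}.
$$

For $t>0$ to be chosen, let $\delta=tv_j$ and $q=|\delta|$. Consider the two priors

$$
\mp t(1-H_{jj})e_j+B_{\pm\delta}
$$

on $\Theta_{k+1}$. Under them, $\beta_j\le-t/2$ and $\beta_j\ge t/2$, respectively. The vector $\delta-t(1-H_{jj})e_j$ lies in the null space of $X$, so Lemma 2 compares both mixtures with the same law $P_V$.

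Under $P_V$, one of the events $\{T\ge0\}$ and $\{T\le0\}$ has probability at least $1/2$. If both total variation distances are at most $1/8$, then one of the priors gives $|T-\beta_j|\ge t/2$ with probability at least $3/8$. It remains to choose $t$.

For part (ii), Theorem 1 permits $t=(R_-/32)\sqrt{\eta/(2n)}$, with distance at most $1/k\le1/8$. Substituting $h=1/(2\sqrt n)$ gives the stated threshold.

For part (i), replace $y$, $X$ and $\beta$ by $y/\sigma$, $X/\sqrt n$ and $\beta/h$. Now $\sigma=1$ and $G_{jj}\le1$. Put

$$
\kappa=k/\sqrt n,\qquad M=\lceil\log\kappa\rceil+2,\qquad
A=e^{-3/2}\sqrt M,\qquad t=\frac{kA}{4M}\sqrt{\frac\eta{2n}} .
$$

The condition of Lemma 2 holds. Also $A^{2m}/m!\le e^{-2m}$ for $m>M$, so Lemma 3 gives

$$
\Delta(\pm tv_j)^2\le\frac{\eta\kappa^2}{32}S_j,\qquad
S_j=\sum_{m>M}e^{-2m}v_j^\top G^{\circ m}v_j .
$$

Each $G^{\circ m}$ is positive semidefinite with trace at most $p$. Consequently,

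$$
\sum_{j=1}^pv_j^\top G^{\circ m}v_j
\le2\operatorname{tr}(HG^{\circ m}H)+2\sum_{j=1}^pH_{jj}^2\le4p .
$$

Thus $\sum_jS_j\le4pe^{-2M}$, and $S_j\le8e^{-2M}/\eta$ outside another set of at most $\eta p/2$ indices. For the remaining indices, $\Delta(\pm tv_j)\le e^{-2}/2$. Both distances are therefore at most $e^{-4}+e^{-2}/4<1/8$. In the original units, the threshold is

$$
\frac{ht}2=\frac{\sqrt\eta\,\sigma k}{8\sqrt2\,e^{3/2}\,n\sqrt M}.
$$

Since $8\sqrt2\,e^{3/2}<51$ and $M\le3+\log\kappa$, part (i) follows. $\square$

PROOF OF THEOREM 6. By scaling, take $\sigma=1$. Let $N$ be feasible for $\Omega_{2k}$, and let $\widehat\beta$ minimize $N(y-X\beta)$ over $\Theta_k$. Then

$$
|a^\top(\widehat\beta-\beta)|\le N\{X(\widehat\beta-\beta)\}\le2N(\varepsilon).
$$

Talagrand's comparison theorem states that (B1) implies $\mathrm E\sup_{u\in U}u^\top\varepsilon\le C\,\mathrm E\sup_{u\in U}u^\top g$ for every bounded set $U$ [Talagrand (1987); see Vershynin (2018), Section 8.6]. Every seminorm is such a supremum. This proves both upper bounds.

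For the lower bounds, fix $0<L<\Omega_k$. Let $\mathcal N$ be the convex set of seminorms with $\mathrm EN(g)\le1$. Jensen's inequality gives $N(u)\le\sqrt{\pi/2}\,\|u\|$ on $\mathcal N$, so $\mathcal N$ is compact under locally uniform convergence. For each $N\in\mathcal N$, some $\delta\in\Theta_k$ satisfies $|a^\top\delta|>LN(X\delta)$. By compactness, finitely many vectors $\delta$ suffice. The minimax theorem gives a convex combination of these inequalities that holds for all $N\in\mathcal N$. After absorbing weights and signs and rescaling, we obtain $\delta_1,\ldots,\delta_m\in\Theta_k$ with $a^\top\delta_i\ge0$ such that, for $z_i=X\delta_i$,

$$
(10)\qquad \sum_ia^\top\delta_i=L,\qquad
\sum_iN(z_i)\le\mathrm EN(g)\quad\text{for every seminorm }N .
$$

If $z_i=0$ and $a^\top\delta_i>0$, the functional is not identified and the risks are infinite. We may therefore assume that every $z_i$ is nonzero.

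The next step is a finite form of the argument of Strassen (1965). The set of arrays $(\mathrm E\{g\psi_i(g)\})_{i\le m}$ with $\sum_i|\psi_i|\le1$ is convex, and it is compact by weak-star compactness. Its support function at $(u_i)$ is $\mathrm E\max_i|u_i^\top g|$. By (10), this is at least $\sum_iu_i^\top z_i$. Hence

$$
z_i=\mathrm E\{g\psi_i(g)\},\qquad \sum_i|\psi_i|\le1,
$$

for some functions $\psi_i$, which we may replace by their odd parts.

Given $g$, draw a label $I$ equal to $i$ with probability $\psi_i^+(g)$, to $-i$ with probability $\psi_i^-(g)$, and to zero otherwise. Set $b=\pm\delta_i/\mathrm E|\psi_i(g)|$ on $\{I=\pm i\}$ and $b=0$ on $\{I=0\}$. By oddness, $Xb=\mathrm E(g\mid I)$ and $\mathrm E|a^\top b|=L$. Jensen's inequality shows that $Xb$ satisfies (B1). The observation $Xb$ can thus arise from parameter zero with error $Xb$, or from parameter $b$ with error zero. For every estimator,

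$$
L\le\mathrm E|T(Xb)|+\mathrm E|T(Xb)-a^\top b| .
$$

It follows that $r_k^*\ge L/2$.

For normal errors, restrict the model to $\beta=\sum_i\gamma_i\sqrt n\,\delta_i/\|z_i\|$. This is a linear model in $\gamma$ whose columns have norm $\sqrt n$. Let $\bar\omega$ denote its version of (2). At $\gamma_i=\|z_i\|/\sqrt n$, the functional equals $L$, and the mean vector has norm

$$
\Big\|\sum_iz_i\Big\|=\Big\|\mathrm E\Big\{g\sum_i\psi_i(g)\Big\}\Big\|\le1 .
$$

Applying (10) to $N(u)=\max_{|S|\le k}\|\Pi_Su\|$ and using (8) gives $\|\gamma\|_1\le3h\sqrt{k\log p}$.

Take $s=\lceil3\sqrt k\log p\rceil$. Then $\log s\le3\log p$, so $\bar\omega(sh/\sqrt{\log s})\ge L/2$. An $s$-sparse $\gamma$ corresponds to an $sk$-sparse $\beta$, and $sk\le4k^{3/2}\log p$. Theorem 2 therefore gives $r_K\ge cL$. Letting $L$ increase to $\Omega_k$ proves both lower bounds. $\square$

PROOF OF (5). Rescale as in the proof of Theorem 5, so that the columns are unit vectors. Let

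$$
J=\{l\ge2:x_l^\top x_1\ge\tfrac14\sqrt{\log p/n}\}.
$$

Standard tail and singular value bounds show that, with probability tending to one, $\tau\ge1/4$, $\max_{j\ne l}|G_{jl}|\le C\sqrt{\log p/n}$ and $|J|\ge p^{0.9}$. The upper bound follows from Theorem 3 with the weights of Example 1.

Write $|J|^{-1}\sum_{l\in J}x_l=\rho x_1+v$, where $v\perp x_1$ and $\rho\ge\frac14\sqrt{\log p/n}$. Given $x_1$ and the inner products $x_l^\top x_1$, the components orthogonal to $x_1$ are independent and centered. Their average $v$ has conditional second moment at most $1/|J|$. Hence $\|v\|^2\le p^{-0.8}$ with probability tending to one.

Take $M=10$, $A^2=0.1\log p$, $t=kA/40$ and $\delta=q=t\mathbf 1_J/|J|$. The condition of Lemma 2 holds. Since $k^2\le n^2\le p^{2/3}$, Lemma 3 gives

$$
\Delta(\pm\delta)^2\le\frac{k^2}{16}\left\{p^{-0.8}+\sum_{m\ge11}(Cn^{-1/5})^m\right\}\to0 .
$$

Also $\|X(\delta-t\rho e_1)\|=t\|v\|\to0$. The mixtures induced by $\mp t\rho e_1+B_{\pm\delta}$ are therefore within $e^{-4}+o(1)$ of $P_V$. As in the proof of Theorem 5, we obtain $r_{k+1}\ge c\,ht\rho\ge c\,\sigma k\log p/n$ in the original units.

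The same argument works with $k-1$ in place of $k$, because $e^{-7/2}<1/8$. Finally, the submodel in which only $\beta_1$ is nonzero gives $r_k\ge c\,\sigma/\sqrt n$. $\square$
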